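\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oa}{\mathcal O}
\newcommand{\Pa}{\mathcal P}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Ea}{\mathcal E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\nsc}{\nu_{\mathrm{sc}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title[Lower large deviations for spin glasses]{Lower large deviations for the free energy and the ground state of mean-field spin glasses}
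\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponential rate of the probability that the free energy, or the ground state energy, of the Sherrington--Kirkpatrick model without external field lies below its typical value. The scale is $N^2$, as predicted by Parisi and Rizzo, and the rate function is a constrained minimum of the Ben Arous--Guionnet functional. As a corollary, the conditioned coupling matrix is asymptotically orthogonally invariant. For $p$-spin models with $p\ge3$, on the cube or on the sphere, the scale is $N^p$ and the rate function is explicit.

Most of the work goes into a Jensen-type inequality for the Ising free energy on orbits of the orthogonal group.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the probability that the maximum of a Gaussian polynomial in many variables is atypically small. Our main example is the quadratic form of a matrix $W_N$ from the Gaussian Orthogonal Ensemble, with density proportional to $\exp(-\frac N4\tr W^2)$.

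On the sphere, the maximum is given by the largest eigenvalue. Its large deviations in the scale $N$ were found by Ben Arous, Dembo and Guionnet \cite{BDG}, and by Ma\"ida \cite{Mai} in the presence of a rank one deformation. These rate functions are infinite below the edge of the spectrum. To reach such values one has to move the whole spectral measure. This happens in the scale $N^2$, with the rate function of Ben Arous and Guionnet \cite{BAG},
\[
I(\nu)=\frac14\int\lambda^2\,d\nu(\lambda)-\frac12\iint\log|\lambda-\lambda'|\,d\nu(\lambda)\,d\nu(\lambda')-\frac38,
\]
which vanishes only at the semicircle law $\nsc$. The resulting lower tail was computed by Dean and Majumdar \cite{DM}.

On the cube one gets the Sherrington--Kirkpatrick (SK) model, and the maximum is no longer a function of the spectrum. For $J$ in the space $\Sym_N$ of real symmetric matrices, put $H_J(\sigma)=\sum_{i<j}J_{ij}\sigma_i\sigma_j$ and
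\[
F_\beta(J)=\frac1\beta\log\Big(2^{-N}\sum_{\sigma\in\{\pm1\}^N}e^{\beta H_J(\sigma)}\Big),\qquad F_\infty(J)=\max_{\sigma\in\{\pm1\}^N}H_J(\sigma).
\]
For $\beta\in(0,\infty]$, $F_\beta(W_N)/N$ converges to a constant $x_\beta>0$ given by the Parisi formula \cite{Tal06}. Deviations above $x_\beta$ have scale $N$; see Talagrand \cite{Tal07} and, for the ground state, Chen, Guionnet, Ko, Lacroix-A-Chez-Toine and Mourrat \cite{CGKLM}. For deviations below $x_\beta$, Parisi and Rizzo \cite{PR} predicted the scale $N^2$ from a replica computation, and this is recorded as an expectation in \cite{CGKLM}. For spherical mixed models, Huang and Sellke \cite{HS} proved that the scale is at least $N^2$, without identifying a rate.

For a compactly supported probability measure $\nu$, let $\Pa_\beta(\nu)$ be the limit of $\frac1N\EE F_\beta(OD_NO^T)$. Here $O$ is Haar distributed on the orthogonal group $\Oa_N$, and $D_N$ is diagonal, with limiting spectral measure $\nu$ and no outliers. For small $\beta$ this limit is expressed by the rank one spherical integral of \cite{GM}, see \cite{BS}. Its existence for all $\beta$, with a variational formula, was obtained recently in \cite{OAI}. Our main result is the following.

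\begin{theo}\label{intro}
For $\beta\in(0,\infty]$ and $0<x<x_\beta$,
\[
\lim_{N\to\infty}\frac1{N^2}\log\PP\big(F_\beta(W_N)\le Nx\big)=-K_\beta(x),
\]
where $K_\beta(x)=\inf\{I(\nu):\Pa_\beta(\nu)\le x\}$. Moreover $0<K_\beta(x)<\infty$.
\end{theo}

This is the whole lower tail, since $F_\beta(W_N)>0$ almost surely. We use \cite{OAI} only to know that a lower and an upper limit coincide. Theorem \ref{main} below, which in particular gives the scale $N^2$, does not depend on it.

The event in Theorem \ref{intro} is not invariant under rotations. Nevertheless, the cheapest way to realize it is to change the eigenvalues and leave the eigenvectors uniform.

\begin{cor}\label{cond}
The infimum defining $K_\beta(x)$ is attained at a unique measure $\nu_x$, which is the image of $\nsc$ under a nondecreasing $1$-Lipschitz map. Let $\widehat W_N$ have the law of $W_N$ given $F_\beta(W_N)\le Nx$, and let $D_N(\nu_x)$ be the diagonal matrix of quantiles of $\nu_x$. One can couple $\widehat W_N$ with a Haar matrix $O$ so that
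\[
\frac1N\,\EE\tr\big(\widehat W_N-OD_N(\nu_x)O^T\big)^2\longrightarrow0 .
\]
\end{cor}

For polynomials of higher degree, the scale is not $N^2$.

\begin{theo}\label{pure}
Let $p\ge3$, and let $\Sigma_N$ be either $\{\pm1\}^N$ or the sphere of radius $\sqrt N$. With independent standard Gaussian coefficients, put
\[
M_N=N^{-(p+1)/2}\max_{\sigma\in\Sigma_N}\sum_{i_1<\dots<i_p}g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad e_p=\lim_N\EE M_N .
\]
Then, for every $t\in(0,1)$,
\[
\lim_{N\to\infty}\binom Np^{-1}\log\PP(M_N\le te_p)=-\psi(t),\qquad \psi(t):=\frac{t^2-1}2-\log t .
\]
\end{theo}

Thus for the largest eigenvalue of a Gaussian tensor, unlike that of a matrix, it is optimal to shrink all entries by the same factor. Theorem \ref{mixed} extends this to all temperatures and to mixtures, where the scale increases by steps as the level decreases. We do not study the expansion of $K_\beta$ at $x_\beta$, for which \cite{PR} predicts the exponent $12/5$ at low temperature.

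Section \ref{sec:orbit} proves a convexity inequality on orthogonal orbits, which makes up for the lack of rotational invariance. In Section \ref{sec:ldp} we combine it with optimal transport to prove a precise form of Theorem \ref{intro}. Section \ref{sec:p} treats $p$-spin models, and Section \ref{sec:cor} derives Corollary \ref{cond}.

\section{A convexity inequality on orthogonal orbits}\label{sec:orbit}

We write $|\cdot|$ for Euclidean and Frobenius norms, $A\cdot B$ for the associated inner product, and $\|\cdot\|$ for the operator norm. For a random $Y$ we put $\|Y\|_2=(\EE|Y|^2)^{1/2}$. The function $F_\beta$ is convex and nonnegative, it vanishes at $0$, and
\begin{equation}\label{lip}
|F_\beta(J)-F_\beta(J')|\le N\|J-J'\|,\qquad F_\infty-\frac{N\log2}\beta\le F_\beta\le F_\infty .
\end{equation}

\begin{prop}\label{jensen}
Let $\beta\in(0,\infty]$. Let $D_N$ be diagonal matrices such that $\max_i|(D_N)_{ii}-Q(\frac i{N+1})|\to0$ for some continuous function $Q$ on $[0,1]$. Let $T_N:\Oa_N\to\Sym_N$ be measurable maps with
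\[
\EE\big[O^TT_N(O)O\big]=D_N,\qquad \sup_N\frac1N\EE|T_N(O)|^2<\infty .
\]
Then
\[
\EE F_\beta(T_N(O))\ge\EE F_\beta(OD_NO^T)-o(N).
\]
The same holds along any subsequence.
\end{prop}

\begin{rmk}
If $F_\beta$ were invariant under conjugation, this would be Jensen's inequality. The difference $T_N(O)-OD_NO^T$ is not assumed small, and it may be designed to penalize the near-maximizers of the Hamiltonian.
\end{rmk}

The proof rests on the fact that a smoothed gradient of $F_\beta$ is nearly equivariant. Fix $\beta<\infty$, $\eta\in(0,1)$, an integer $L$ and reals $d_1,\dots,d_L$. Constants $c,C$ may depend on them, and $N$ is large. Let $P_1,\dots,P_L$ be diagonal projections with sum $\mathrm{Id}$ and ranks $N_a\ge N/(2L)$. Put
\[
D=\sum_ad_aP_a,\qquad J=ODO^T .
\]
Let $S$ be a uniform subset of $\{1,\dots,N\}$ of size $n=N-\lceil\eta N\rceil$, independent of $O$. Let $\Sigma_S$ be the set of $\sigma\in\RR^N$ with $\sigma_i=\pm1$ on $S$ and $\sigma_i=0$ elsewhere. We denote by $\la\cdot\ra$ the average over $\Sigma_S$ with weights proportional to $e^{\beta H_J(\sigma)}$. In terms of $u=O^T\sigma$, these weights are proportional to $e^{\beta u\cdot Du/2}$. Define
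\[
X(O)=\EE_S\la uu^T\ra .
\]
Then $|X|\le N$. Moreover,
\begin{equation}\label{sym}
X(bO)=X(O),\qquad X(Oh^T)=hX(O)h^T
\end{equation}
for every signed permutation matrix $b$ and every orthogonal $h$ commuting with all the $P_a$.

Let $\mathcal V_k\subset L^2(\Oa_N)$ be the space of polynomials of degree at most $k$ in the entries of $O$. Let $\Pi_k$ be the orthogonal projection onto $\Ha_k=\mathcal V_k\ominus\mathcal V_{k-1}$, applied entrywise to matrices. Put $k_N=\lfloor\log^2N\rfloor$. The key estimate is the following.

\begin{lem}\label{key}
We have $\sum_{k=1}^{k_N}\|\Pi_kX\|_2^2=o(N)$.
\end{lem}

\subsection{Some preliminary results}

Let $o_i=O^Te_i$ be the $i$th row of $O$, so that $u=\sum_i\sigma_io_i$. The spins outside $S$ were removed in order to obtain the next lemma.

\begin{lem}\label{field}
There are $c,C>0$ such that $\EE\la\exp(c\,(o_i\cdot P_au)^2)\ra\le C$ for all $i$ and $a$.
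\end{lem}

\begin{proof}
Fix $S$. Let $u'=\sum_{j\in S\setminus\{i\}}\sigma_jo_j$, and let $\la\cdot\ra'$ be the Gibbs average for the set $S\setminus\{i\}$. It depends only on $(o_j)_{j\in S\setminus\{i\}}$. If $i\in S$, then $\la\cdot\ra$ is obtained from $\la\cdot\ra'$ and a uniform $\sigma_i$ by the density
\[
\frac{\exp(\beta\sigma_i\,o_i\cdot Du')}{\la\cosh(\beta\,o_i\cdot Du')\ra'},
\]
whose denominator is at least $1$. Also $|o_i\cdot P_au|\le1+|o_i\cdot P_au'|$. So, whether or not $i\in S$,
\[
\la e^{c(o_i\cdot P_au)^2}\ra\le e^{2c}\big\la e^{2c(o_i\cdot P_au')^2+\beta|o_i\cdot Du'|}\big\ra' .
\]
Given $(o_j)_{j\in S\setminus\{i\}}$, the vector $o_i$ is uniform on the unit sphere of a subspace of dimension at least $\eta N$. Comparing its moments with Gaussian moments, we see that $\exp(\eta(o_i\cdot v)^2/4)$ has conditional mean at most $\sqrt2$ for any fixed $v$ with $|v|\le\sqrt N$. Since $|u'|\le\sqrt N$, the Cauchy--Schwarz inequality gives the claim with $c=\eta/16$.
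\end{proof}

The second lemma says that an invariant element of $\Ha_k$ can be detected on $k/4$ rows.

\begin{lem}\label{tensor}
Let $1\le k\le\sqrt N/2$ and $r=\lfloor k/4\rfloor$. Let $Y\in\Ha_k$ satisfy $Y(bO)=Y(O)$ for all signed permutation matrices $b$. Then
\[
\|Y\|_2^2\le k^kN^r\,\big\|\EE[Y\mid o_1,\dots,o_r]\big\|_2^2 .
\]
Moreover, $Y=0$ if $k$ is odd or $k=2$.
\end{lem}

\begin{proof}
For $Z\in\Ha_k$, let $\iota Z$ be the array of the numbers $\EE[Z(O)O_{i_1j_1}\cdots O_{i_kj_k}]$. The map $\iota$ is injective. It intertwines left translations with the tensor action of $\Oa_N$ on the indices $i_1,\dots,i_k$. Contracting two of these indices gives $0$, because $O^TO=\mathrm{Id}$ and $Z$ is orthogonal to polynomials of lower degree. The map $\iota(\iota^*\iota)^{-1/2}$ is an isometric intertwiner with the same range.

Conditioning on $o_1,\dots,o_r$ amounts to averaging over left translations by the subgroup fixing $e_1,\dots,e_r$. Apply the isometry and fix $j_1,\dots,j_k$. It then suffices to prove
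\begin{equation}\label{tens}
|s|^2\le k^kN^r|\bar s|^2
\end{equation}
for a tensor $s=(s_{i_1\dots i_k})$ which is invariant under signed permutations and has all its contractions zero. Here $\bar s$ is the average of $s$ over that subgroup.

The entry $s_{i_1\dots i_k}=s_\pi$ depends only on the partition $\pi$ of $\{1,\dots,k\}$ recording which indices are equal. It vanishes unless all blocks of $\pi$ have even size. Let $m_j$ be the maximum of $|s_\pi|$ over partitions with $j$ blocks, and let $m_0=0$. The tensors $s$ and $\bar s$ agree on $\{1,\dots,r\}^k$, so $m_j\le|\bar s|$ for $j\le r$.

If $j>r$, a partition into $j$ even blocks has a block of size two. Contracting this block gives
\[
(N-j+1)s_\pi+\sum_{\pi'}s_{\pi'}=0,
\]
where $\pi'$ runs over the $j-1$ partitions obtained by merging it with another block. Hence $m_j\le N^{-1/2}m_{j-1}$ for $j>r$, and so $N^jm_j^2\le N^r|\bar s|^2$ for every $j$. There are at most $k^k$ partitions, and one with $j$ blocks accounts for at most $N^j$ entries. This proves \eqref{tens}. The same relations give $s=0$ when $k$ is odd or $k=2$.
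\end{proof}

\subsection{Proof of Lemma \ref{key}}

Let $k$ be even with $4\le k\le k_N$, and let $r=\lfloor k/4\rfloor$. All estimates will be uniform in $k$. Let $V$ be the $N\times r$ matrix with columns $o_1,\dots,o_r$. Put $f(V)=\EE[X\mid V]$, which is defined for every $V$ as a group average. We will construct a matrix-valued polynomial $\hat f$ in $V$, of degree less than $k$, such that
\begin{equation}\label{approx}
\|f-\hat f\|_2\le C\sqrt N\,N^{-k/5}.
\end{equation}
This is enough. Indeed, $\Pi_k$ commutes with left translations, so
\[
\EE[\Pi_kX\mid V]=\Pi_kf=\Pi_k(f-\hat f).
\]
By \eqref{sym}, Lemma \ref{tensor} applies to each entry of $\Pi_kX$, and it gives
\[
\|\Pi_kX\|_2^2\le Ck^kN^{k/4}N^{1-2k/5}=CN\,(kN^{-3/20})^k .
\]
These bounds sum to $o(N)$, and the other values of $k$ contribute nothing.

\smallskip\noindent
$\bullet$ \textbf{The form of $f$.}
Put $\Gamma_a=V^TP_aV$ and $\Gamma=(\Gamma_1,\dots,\Gamma_L)$, so that $\sum_a\Gamma_a=\mathrm{Id}$. Let $\eps=1/50$. Call $V$ \emph{typical} if
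\[
\Big\|\Gamma_a-\frac{N_a}N\,\mathrm{Id}\Big\|\le N^{-1/2+\eps}\quad\text{for all }a .
\]
The entries of $\Gamma_a$ are $2$-Lipschitz functions of $O$, and $V$ has the same law under the Haar measure of $SO(N)$. By concentration on that group \cite[Chapter 5]{Mec}, $V$ is typical with probability at least $1-e^{-N^\eps}$.

For typical $V$, the matrix $E_a=P_aV\Gamma_a^{-1/2}$ is an isometry from $\RR^r$ into the range of $P_a$. Let $E=(E_1,\dots,E_L)$, and let $y(\Gamma)$ be the $Lr\times r$ matrix with blocks $\Gamma_a^{1/2}$. Then $V=Ey(\Gamma)$. Put
\[
z=E^Tu\in\RR^{Lr},\qquad u_a=(P_a-E_aE_a^T)u .
\]
By \eqref{sym}, $f(hV)=hf(V)h^T$. In particular, $f(V)$ commutes with the orthogonal group of the range of each $P_a-E_aE_a^T$. Therefore
\[
f(V)=\sum_a\alpha_a(P_a-E_aE_a^T)+EBE^T,
\]
where
\[
\alpha_a=\frac{\EE[\la|u_a|^2\ra\mid V]}{N_a-r},\qquad B=\EE[\la zz^T\ra\mid V].
\]
The matrices $h$ act transitively on the possible $E$, so $\alpha_a$ and $B$ depend only on $\Gamma$. With $G_{ab}=\Gamma_a^{-1/2}(B_{ab}-\delta_{ab}\alpha_a\mathrm{Id})\Gamma_b^{-1/2}$, we get
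\begin{equation}\label{form}
f(V)=\sum_a\alpha_a(\Gamma)P_a+\sum_{a,b}P_aV\,G_{ab}(\Gamma)\,V^TP_b .
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Choice of a base point.}
For typical $V$ we have $|z|^2\le4L\sum_a\sum_{i\le r}(o_i\cdot P_au)^2$. By convexity,
\[
\exp(N^{-\eps}|z|^2)\le\frac1{Lr}\sum_a\sum_{i\le r}\exp\big(c\,(o_i\cdot P_au)^2\big).
\]
Lemma \ref{field} thus provides a typical $V^0=Ey(\Gamma^0)$ such that $\EE_0\la\exp(N^{-\eps}|z|^2)\ra\le C$. Here $\EE_0$ is the expectation over $S$ and over $O$ conditioned on $V=V^0$. We keep this $E$ from now on. Under $\EE_0$, the event
\[
\mathcal G=\big\{\la\exp(N^{-\eps}|z|^2)\ra\le\exp(N^\eps)\big\}
\]
fails with probability at most $Ce^{-N^\eps}$. On $\mathcal G$, Jensen's inequality gives
\begin{equation}\label{good}
\la\exp(tN^{-2\eps}|z|^2)\ra\le e^t,\qquad0\le t\le2 .
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Analytic dependence on $\Gamma$.}
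Let $\Omega$ be the set of $L$-tuples of complex symmetric matrices with $\sum_a\Gamma_a=\mathrm{Id}$ and $\max_a\|\Gamma_a-\Gamma_a^0\|\le N^{-3\eps}$. For $\Gamma\in\Omega$ put $y=y(\Gamma)$, $y_0=y(\Gamma^0)$ and
\[
A=yy_0^T+(\mathrm{Id}-yy^T)(\mathrm{Id}-y_0y_0^T),\qquad R=A(A^TA)^{-1/2}.
\]
Square roots are defined by power series, around $(N_a/N)\mathrm{Id}$ for $\Gamma_a$ and around $\mathrm{Id}$ for $A^TA$. Then $R$ is holomorphic in $\Gamma$, and $\|R-\mathrm{Id}\|\le CN^{-3\eps}$. For real $\Gamma$, the matrix $R$ is orthogonal. It satisfies $Ry_0=y$, because $Ay_0=y$ and $A^Ty=y_0$.

Let $\Gamma\in\Omega$ be real, and put $\widetilde R=\mathrm{Id}+E(R-\mathrm{Id})E^T\in\Oa_N$. The map $O\mapsto O\widetilde R^T$ sends the Haar measure conditioned on $V=V^0$ to the Haar measure conditioned on $V=Ey(\Gamma)$. For fixed $\sigma$, it replaces $z$ by $Rz$ and leaves each $u_a$ unchanged. So it adds to $\beta u\cdot Du/2$ the quantity
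\[
\Theta=\frac\beta2\,z^T\big(R^TE^TDER-E^TDE\big)z .
\]
Consequently,
\[
\alpha_a(\Gamma)=\frac1{N_a-r}\,\EE_0\frac{\la|u_a|^2e^\Theta\ra}{\la e^\Theta\ra},\qquad B(\Gamma)=\EE_0\frac{R\la zz^Te^\Theta\ra R^T}{\la e^\Theta\ra}.
\]
Define $\tilde\alpha_a$ and $\widetilde B$ by inserting the indicator of $\mathcal G$ in these expectations, and define $\widetilde G_{ab}$ from them as before. Since $|u|^2\le N$, this changes the values at real $\Gamma$ by at most $CNe^{-N^\eps}$.

For every $\Gamma\in\Omega$ we have $|\Theta|\le CN^{-3\eps}|z|^2$. On $\mathcal G$, \eqref{good} therefore yields
\[
|\la e^\Theta\ra-1|\le e^{CN^{-\eps}}-1\le\frac12,\qquad\big\la(1+N^{-2\eps}|z|^2)\,|e^\Theta|\big\ra\le e^2 .
\]
Thus $\tilde\alpha_a$ and $\widetilde G_{ab}$ are holomorphic on $\Omega$, with $|\tilde\alpha_a|\le C$ and $|\widetilde G_{ab}|\le CN^{2\eps}$.

\smallskip\noindent
$\bullet$ \textbf{Taylor approximation.}
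In \eqref{form}, replace $\alpha_a$ by the Taylor polynomial of $\tilde\alpha_a$ at $\Gamma^0$ of degree $k/2-1$. Replace $G_{ab}$ by that of $\widetilde G_{ab}$ of degree $k/2-2$. As $\Gamma$ is quadratic in $V$, this defines a polynomial $\hat f$ of degree at most $k-2$.

For typical $V$, the distance from $\Gamma$ to $\Gamma^0$, divided by the radius of $\Omega$, is at most $2N^{-1/2+4\eps}\le\delta:=N^{-2/5}$. Cauchy's estimates on the complex line through $\Gamma^0$ and $\Gamma$ give
\[
|f(V)-\hat f(V)|\le C\sqrt N\delta^{k/2}+CN^{2\eps}\delta^{k/2-1}+CN^2e^{-N^\eps}\le C\sqrt N\,N^{-k/5}.
\]
For arbitrary $V$ we have $|f(V)|\le N$, and Cauchy's estimates give $|\hat f(V)|\le N^k$. Since $k\le\log^2N$, atypical $V$ contribute a negligible amount to \eqref{approx}. The lemma is proved. \hfill$\Box$

\subsection{Proof of Proposition \ref{jensen}}

By \eqref{lip} we may assume $\beta<\infty$. For $L$ large, $D_N$ is as close as we wish in operator norm to a matrix $D=\sum_ad_aP_a$ as above. Replacing $T_N$ by $T=T_N+O(D-D_N)O^T$ and using \eqref{lip} again, we may assume that $\EE[O^TT(O)O]=D$.

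\smallskip\noindent
$\bullet$ \textbf{Smoothing.}
Let $\mathcal L_{ij}$ be the derivative along left multiplication by $\exp(t(e_ie_j^T-e_je_i^T))$, and let $\Delta=N^{-1}\sum_{i<j}\mathcal L_{ij}^2$. Then $e^{s\Delta}$ is a Markov semigroup, symmetric in $L^2(\Oa_N)$.

We recall two facts about the irreducible representation of $SO(N)$ with highest weight $\lambda_1\ge\dots\ge|\lambda_{\lfloor N/2\rfloor}|$; see \cite{GW}. Its matrix coefficients are polynomials of degree at most $|\lambda|=\sum_i|\lambda_i|$. On them, $-\Delta$ acts by the scalar
\[
\frac1N\sum_i\lambda_i(\lambda_i+N-2i)\ge\frac1N\sum_i|\lambda_i|(N+1-2i)\ge\frac{|\lambda|}2,
\]
the last step being Chebyshev's sum inequality. By the Peter--Weyl theorem,
\begin{equation}\label{decay}
\|e^{s\Delta}Z\|_2\le e^{-sk/2}\|Z\|_2
\end{equation}
whenever $Z$ is orthogonal to $\mathcal V_k$ on each of the two components of $\Oa_N$. The weight $(2,0,\dots,0)$ gives, for deterministic symmetric $A$,
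\begin{equation}\label{two}
e^{s\Delta}(OAO^T)=e^{-2s}OAO^T+(1-e^{-2s})\frac{\tr A}N\,\mathrm{Id}.
\end{equation}

Write $X=\EE X+X'+X''$ with $X'=\sum_{k=1}^{k_N}\Pi_kX$. The function $X''$ is orthogonal to $\mathcal V_{k_N}$, and it is unchanged when a row of $O$ changes sign. A monomial of degree less than $N$ omits some row, and changing the sign of that row exchanges the two components of $\Oa_N$. So $X''$ is orthogonal to $\mathcal V_{k_N}$ on each component. Hence \eqref{decay} applies to the entries of $OX''O^T$ with $k=k_N-2$. Since $\|X''\|_2\le N$, we get $\|e^{s\Delta}(OX''O^T)\|_2\to0$ for every fixed $s>0$.

Now put
\[
M(O)=\EE_S\la\sigma\sigma^T\ra-\frac nN\,\mathrm{Id}=OX(O)O^T-\frac nN\,\mathrm{Id}.
\]
We treat $X'$ by Lemma \ref{key} and $\EE X$ by \eqref{two}. This gives deterministic matrices $A_N$ such that
\begin{equation}\label{equiv}
\|e^{s\Delta}M-OA_NO^T\|_2=o(\sqrt N).
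\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Convexity.}
Let $F^S_\beta$ be defined like $F_\beta$, with the uniform average over $\Sigma_S$. Jensen's inequality in the spins outside $S$ gives $F_\beta\ge F_\beta^S$. Setting these spins to zero changes $H_J$ by at most $3\sqrt\eta\,\|D\|N$, so
\[
F^S_\beta(J)\ge F_\beta(J)-3\sqrt\eta\,\|D\|N .
\]
By convexity, $F_\beta^S(J')\ge F_\beta^S(J)+\la H_{J'-J}(\sigma)\ra$ for every $J'\in\Sym_N$. We average over $S$ and use that $M$ has zero diagonal:
\[
F_\beta(J')\ge F_\beta(J)+\tfrac12(J'-J)\cdot M-3\sqrt\eta\,\|D\|N .
\]
Take $J'=e^{s\Delta}T$, for which $\EE F_\beta(J')\le\EE F_\beta(T)$ by Jensen's inequality. Decompose
\[
J'-J=e^{s\Delta}(T-J)+(e^{s\Delta}J-J).
\]
By \eqref{two}, the second term has operator norm at most $4s\|D\|$. It therefore contributes at least $-4s\|D\|N$. For the first term, \eqref{equiv} and $\|T-J\|_2\le C\sqrt N$ give
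\begin{align*}
\EE\big[e^{s\Delta}(T-J)\cdot M\big]&=\EE\big[(T-J)\cdot e^{s\Delta}M\big]\\
&=\big(\EE[O^TTO]-D\big)\cdot A_N+o(N)=o(N).
\end{align*}
Hence $\EE F_\beta(T)\ge\EE F_\beta(J)-(4s+3\sqrt\eta)\|D\|N-o(N)$. We conclude by letting $s$ and $\eta$ go to zero after $N\to\infty$. \hfill$\Box$

\section{Large deviations for the Sherrington--Kirkpatrick model}\label{sec:ldp}

We first state Theorem \ref{intro} in a form which does not presuppose the existence of $\Pa_\beta$.

\begin{defi}
For a compactly supported probability measure $\nu$ with quantile function $Q_\nu$, let $D_N(\nu)$ be the diagonal matrix with entries $Q_\nu(\frac i{N+1})$. Let $\Pa_\beta^+(\nu)$ and $\Pa_\beta^-(\nu)$ be the upper and lower limits of $\frac1N\EE F_\beta(OD_N(\nu)O^T)$. Put
\[
K^\pm_\beta(x)=\inf\{I(\nu):\nu\text{ compactly supported},\ \Pa^\pm_\beta(\nu)\le x\}.
\]
\end{defi}

\begin{theo}\label{main}
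Let $\beta\in(0,\infty]$, $0<x<x_\beta$ and $\kappa_N=-N^{-2}\log\PP(F_\beta(W_N)\le Nx)$. Then $\liminf_N\kappa_N>0$, and
\[
K_\beta^-(x)\le\liminf_N\kappa_N\le\limsup_N\kappa_N\le K_\beta^+(x)<\infty .
\]
\end{theo}

The main theorem of \cite{OAI} concerns deterministic diagonal matrices $D_N$ whose spectral measures converge to a compactly supported law, and whose extreme eigenvalues converge to the edges of its support. It states that
\[
\frac1N\EE\log\Big(2^{-N}\sum_\sigma\exp\big(\tfrac12\sigma\cdot OD_NO^T\sigma\big)\Big)
\]
converges, and it expresses the limit by a Parisi-type formula involving the $R$-transform of that law. Applied to $\beta D_N(\nu)$, it gives $\Pa_\beta^+=\Pa_\beta^-$ for $\beta<\infty$, and then for $\beta=\infty$ by \eqref{lip}. So Theorem \ref{intro} follows from Theorem \ref{main}.

We need some classical facts about the GOE. Write $W_N=O\Lambda O^T$, where $\Lambda$ contains the eigenvalues in increasing order and $O$ is an independent Haar matrix. By Wigner's theorem and the convergence of the extreme eigenvalues,
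\begin{equation}\label{wigner}
\EE\|\Lambda-D_N(\nsc)\|^2\to0 .
\end{equation}
In particular $\Pa_\beta^\pm(\nsc)=x_\beta$. The spectral measure of $W_N$ satisfies a large deviation principle in the scale $N^2$ with good rate function $I$ \cite{BAG}. Its lower bound is proved by confining each eigenvalue near the corresponding quantile \cite[Section 2.6.1]{AGZ}. That is, for compactly supported $\nu$ and $\eps>0$,
\begin{equation}\label{box}
\liminf_N\frac1{N^2}\log\PP\big(\|\Lambda-D_N(\nu)\|\le\eps\big)\ge-I(\nu).
\end{equation}

We also need two results from optimal transport. Below, $\Ent$ denotes relative entropy, and a \emph{monotone contraction} is a $1$-Lipschitz gradient of a convex function.

\begin{fact}\label{ot}
Let $g$ have the standard Gaussian law $\gamma$ on a Euclidean space.
\begin{enumerate}
\item If $\Aa$ is closed and convex with $\gamma(\Aa)>0$, there is a unique monotone contraction $T$ such that $T(g)$ has law $\gamma(\cdot\mid\Aa)$. It takes all its values in $\Aa$, and $\det\nabla T>0$ almost everywhere.
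\item If $T$ is a monotone contraction with $\det\nabla T>0$ almost everywhere, then the entropy of the law of $T(g)$ relative to $\gamma$ is
\[
\Ea(T):=\EE\Big[\frac{|T(g)|^2-|g|^2}2-\log\det\nabla T(g)\Big].
\]
\end{enumerate}
In particular, the map in (1) satisfies $\Ea(T)=-\log\gamma(\Aa)$.
\end{fact}

Part (1) is Brenier's theorem \cite{Bre} together with Caffarelli's contraction theorem \cite{Caf}. Part (2) is the change of variables formula. Its use together with the concavity of $\log\det$ goes back to McCann \cite{McC} and Talagrand \cite{Tal96}. Finally, for any probability measure $\rho$ and any event $\mathcal B$,
\begin{equation}\label{ent}
\rho(\mathcal B)\log\frac1{\gamma(\mathcal B)}\le\Ent(\rho\mid\gamma)+\log2 .
\end{equation}

The matrix $\sqrt{N/2}\,W_N$ is a standard Gaussian vector in $\Sym_N$, and the set $\Aa=\{F_\beta\le Nx\}$ is closed and convex. After rescaling, Fact \ref{ot} gives a monotone contraction $T$ such that $T(W_N)$ has the law of $W_N$ conditioned on $\Aa$. The main step towards Theorem \ref{main} is the following.

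\begin{prop}\label{upper}
Every subsequence has a further subsequence along which the following holds. There is a nondecreasing $1$-Lipschitz function $f$ such that the image $\nu$ of $\nsc$ under $f$ satisfies $\Pa_\beta^-(\nu)\le x$ and
\[
\kappa_N\ge I(\nu)+\frac1{4N}\EE\big|T(W_N)-OD_N(\nu)O^T\big|^2-o(1).
\]
\end{prop}

\subsection{Proof of Proposition \ref{upper}}
\mbox{}

\smallskip\noindent
$\bullet$ \textbf{Averaging the transport map.}
In the present normalization,
\[
N^2\kappa_N=\Ea(T)=\EE\Big[\frac N4\big(|T(W_N)|^2-|W_N|^2\big)-\log\det\nabla T(W_N)\Big].
\]
The set $\Aa$ does not constrain the diagonal, and it is invariant under conjugation by diagonal sign matrices. So $\EE T(W_N)=0$. The Gaussian Poincar\'e inequality then gives $\EE|T(W_N)|^2\le\EE|W_N|^2=N+1$.

For $U\in\Oa_N$, the map $T^U(A)=U^TT(UAU^T)U$ is a monotone contraction, and $\Ea(T^U)=\Ea(T)$. Let $\bar T$ be the Haar average of $T^U$. It is a monotone contraction which commutes with orthogonal conjugations. The operation $T\mapsto\bar T$ is an orthogonal projection in $L^2$, and $\log\det$ is concave on positive matrices. Therefore
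\begin{equation}\label{gain}
N^2\kappa_N\ge\Ea(\bar T)+\frac N4\,\EE|T(W_N)-\bar T(W_N)|^2 .
\end{equation}
In particular $\det\nabla\bar T>0$ almost everywhere.

\smallskip\noindent
$\bullet$ \textbf{The averaged map acts on eigenvalues.}
Let $\Lambda_0=D_N(\nsc)$, with entries $\lambda_1<\dots<\lambda_N$, and let $D_N=\bar T(\Lambda_0)$. This matrix commutes with all diagonal sign matrices, so it is diagonal; call its entries $d_i$. Exchanging $\lambda_i$ and $\lambda_j$ exchanges $d_i$ and $d_j$. As $\bar T$ is monotone and $1$-Lipschitz, it follows that
\[
0\le d_j-d_i\le\lambda_j-\lambda_i\qquad(i<j).
\]
By \eqref{wigner},
\begin{equation}\label{close}
\EE|\bar T(W_N)-OD_NO^T|^2\le\EE|\Lambda-\Lambda_0|^2=o(N).
\end{equation}
Thus $|D_N|^2\le CN$. Since also $d_N-d_1\le4$, the $d_i$ are uniformly bounded. By the Arzel\`a--Ascoli theorem, along a further subsequence we have $\max_i|d_i-f(\lambda_i)|\to0$ for some nondecreasing $1$-Lipschitz $f$. The image $\nu$ of $\nsc$ under $f$ has a continuous quantile function, and $\|D_N-D_N(\nu)\|\to0$.

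\smallskip\noindent
$\bullet$ \textbf{The constraint survives the averaging.}
Put $T_N(O)=T(O\Lambda_0O^T)$. By definition of $\bar T$, we have $\EE[O^TT_N(O)O]=D_N$. Since $T$ is $1$-Lipschitz, $\EE|T_N(O)|^2\le CN$. Since $T$ takes its values in $\Aa$, Proposition \ref{jensen} gives
\[
Nx\ge\EE F_\beta(T_N(O))\ge\EE F_\beta(OD_N(\nu)O^T)-o(N).
\]
Hence $\Pa^-_\beta(\nu)\le x$.

\smallskip\noindent
$\bullet$ \textbf{The entropy of the averaged map.}
By \eqref{close} and the Hoffman--Wielandt inequality, the spectral measure of $\bar T(W_N)$ converges to $\nu$ in probability. Apply \eqref{ent} to the law of $\bar T(W_N)$, and to the event that the spectral measure lies in a closed ball around $\nu$. The large deviation upper bound and the lower semicontinuity of $I$ give $\Ea(\bar T)\ge N^2(I(\nu)-o(1))$. Together with \eqref{gain} and \eqref{close}, this proves the proposition. \hfill$\Box$

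\subsection{Proof of Theorem \ref{main}}

Apply Proposition \ref{upper} to a subsequence realizing $\liminf_N\kappa_N$. We get $\liminf_N\kappa_N\ge I(\nu)\ge K_\beta^-(x)$. Since $\Pa^-_\beta(\nu)\le x<x_\beta$, we have $\nu\ne\nsc$, and so $I(\nu)>0$.

For the other bound, let $\nu$ be compactly supported with $I(\nu)<\infty$ and $\Pa_\beta^+(\nu)\le x$. Let $\nu^t$ be its dilation by $t\in(0,1)$. Convexity gives $F_\beta(tJ)\le tF_\beta(J)$, hence $\Pa_\beta^+(\nu^t)\le tx$. Choose $\eps>0$ with $tx+2\eps<x$. On the event $\|\Lambda-D_N(\nu^t)\|\le\eps$, and for large $N$, \eqref{lip} gives
\[
\EE[F_\beta(W_N)\mid\Lambda]\le N(tx+2\eps).
\]
As $F_\beta\ge0$, Markov's inequality shows that $\PP(W_N\in\Aa\mid\Lambda)$ is bounded below by a positive constant on this event. By \eqref{box},
\[
\limsup_N\kappa_N\le I(\nu^t)\le I(\nu)-\tfrac12\log t .
\]
Letting $t\to1$ and optimizing over $\nu$, we obtain $\limsup_N\kappa_N\le K^+_\beta(x)$. This is finite, because the dilation of $\nsc$ by $x/x_\beta$ is admissible. \hfill$\Box$

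\section{Large deviations for $p$-spin models}\label{sec:p}

Let $\Sigma_N$ be the cube or the sphere of radius $\sqrt N$, with its uniform probability measure $d\sigma$. Fix $\bar p\ge3$ and $a=(a_2,\dots,a_{\bar p})$ with nonnegative entries. Let $g=(g_A)$ be independent standard Gaussian variables, indexed by the subsets of $\{1,\dots,N\}$ with $2\le|A|\le\bar p$. With $\sigma_A=\prod_{i\in A}\sigma_i$, put
\[
H(\sigma)=\sum_Aa_{|A|}N^{-(|A|-1)/2}g_A\sigma_A,\qquad F_\beta(g)=\frac1\beta\log\int_{\Sigma_N}e^{\beta H(\sigma)}d\sigma,
\]
and $F_\infty(g)=\max_{\Sigma_N}H$.

Let $\Phi_\beta(a)$ be the limiting free energy of the mixed model with covariance $N\sum_q\frac{a_q^2}{q!}(\sigma\cdot\sigma'/N)^q$. It is given by the Parisi formula on the cube \cite{Pan} and by the Crisanti--Sommers formula on the sphere \cite{Che}. The limiting ground state energy is $\Phi_\infty=\lim_{\beta\to\infty}\Phi_\beta$; see \cite{CS} for the sphere. The function $\Phi_\beta$ is convex and even in each $a_q$. Hence it is continuous, and nondecreasing in each $a_q\ge0$. Put
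\[
x_p=\Phi_\beta(0,\dots,0,a_p,\dots,a_{\bar p}),\qquad\text{so that}\qquad x_2\ge x_3\ge\dots\ge x_{\bar p+1}=0 .
\]

\begin{theo}\label{mixed}
Let $\beta\in(0,\infty]$, $3\le p\le\bar p$ and $x_{p+1}<x<x_p$. Let $t\in(0,1)$ be the unique solution of $\Phi_\beta(0,\dots,0,ta_p,a_{p+1},\dots,a_{\bar p})=x$. Then
\[
\lim_{N\to\infty}\binom Np^{-1}\log\PP(F_\beta(g)\le Nx)=-\psi(t).
\]
\end{theo}

Uniqueness of $t$ follows from convexity. Since $\Phi_\infty$ is homogeneous of degree one, Theorem \ref{pure} is a special case. The window $x_3<x<x_2$ of a mixture containing both two-spin and higher terms is not treated in this paper.

\subsection{Some preliminary results}

Let $F'_\beta\le F_\beta$ be obtained by restricting the integral to $\Sigma_N'=\{\sigma\in\Sigma_N:\max_i|\sigma_i|\le\log N\}$.

\begin{lem}\label{trunc}
For $\beta\in(0,\infty]$ we have $\EE F_\beta/N\to\Phi_\beta(a)$. For $\beta<\infty$ we also have $\EE F'_\beta/N\to\Phi_\beta(a)$. Both limits are locally uniform in $a$.
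\end{lem}

\begin{proof}
The mixed model has Hamiltonian $H+H''$, where $H''$ is independent of $H$ and collects the monomials with a repeated index. Denote its free energies on $\Sigma_N$ and $\Sigma_N'$ by $\widehat F_\beta$ and $\widehat F'_\beta$. By Jensen's inequality, $\EE F'_\beta\le\EE F_\beta\le\EE\widehat F_\beta$.

Let $\beta<\infty$. On $\Sigma_N'$, the variance of $H''(\sigma)$ is at most $CN^{-1}\sum_i\sigma_i^4\le C\log^2N$. So $\EE\widehat F'_\beta\le\EE F'_\beta+C\beta\log^2N$. On the cube, $\widehat F_\beta'=\widehat F_\beta$. On the sphere, the averaged Gibbs measure of $H+H''$ is uniform by rotational invariance. Thus $\widehat F_\beta-\widehat F'_\beta\to0$ in probability, and Gaussian concentration gives $\EE\widehat F_\beta-\EE\widehat F'_\beta=o(N)$. This proves the convergence for $\beta<\infty$.

For $\beta=\infty$, use $\EE F_{\beta'}\le\EE F_\infty\le\EE\widehat F_\infty$ and let $\beta'\to\infty$. Local uniformity follows from convexity in $a$.
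\end{proof}

The next lemma plays the role of Lemma \ref{key}. The use of Hermite expansions for such chaos estimates is due to Chatterjee \cite{Cha}. The parity rule in the proof is familiar from \cite{ALR}, and from \cite{CKS} in the setting of Hermite coefficients. Let $e^{s\mathcal L}$ be the Ornstein--Uhlenbeck semigroup, which multiplies the Hermite component of degree $k$ by $e^{-sk}$.

\begin{lem}\label{hermite}
Let $\beta<\infty$, $s>0$ and $p\ge3$. Suppose that $a$ stays in a bounded set and that $a_q=0$ for $q<p$. Let $m_A(g)$ be the Gibbs average of $\sigma_A$ on $\Sigma_N'$. There are numbers $c_A$, equal to zero when $|A|<p$, such that for $2\le q\le\bar p$,
\[
\sum_{|A|=q}\|e^{s\mathcal L}m_A-c_Ag_A\|_2^2\le N^{q/2+2-p+o(1)} .
\]
\end{lem}

\begin{proof}
The component of degree $k$ of $m_A$ has squared norm
\[
\frac1{k!}\sum_{A_1,\dots,A_k}\big(\EE\,\partial_{A_1}\cdots\partial_{A_k}m_A\big)^2 .
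\]
Only sets of sizes $q_j=|A_j|\ge p$ contribute. The derivative equals $\prod_j\beta a_{q_j}N^{-(q_j-1)/2}$ times the joint cumulant of $\sigma_A,\sigma_{A_1},\dots,\sigma_{A_k}$ under the Gibbs measure. By the moment--cumulant formula, this cumulant is at most $((k+1)^2\log^{\bar p}N)^{k+1}$ in absolute value.

Changing the sign of all $g_B$ with $i\in B$ has the effect of changing the sign of $\sigma_i$. So the expected derivative vanishes unless every index belongs to an even number of the sets $A,A_1,\dots,A_k$. Hence the component of degree $0$ vanishes. The component of degree $1$ is a multiple of $g_A$, and it vanishes if $|A|<p$.

For given sizes, with total $\ell=q+\sum_jq_j$, at most $(\ell N)^{\ell/2}$ tuples satisfy the parity condition: pair up the $\ell$ positions, then choose an index for each pair. For $2\le k\le k_N$, the squared norms of the components of degree $k$, summed over $|A|=q$, are therefore at most
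\[
(\log N)^{Ck}\max_{q_1,\dots,q_k\ge p}N^{\ell/2-\sum_j(q_j-1)}\le N^{q/2}\big((\log N)^CN^{1-p/2}\big)^k .
\]
As $p\ge3$, the sum over these $k$ is at most $N^{q/2+2-p+o(1)}$. After applying $e^{s\mathcal L}$, the higher degrees contribute at most $N^q(\log N)^{2\bar p}e^{-2sk_N}$, which is negligible.
\end{proof}

\subsection{Proof of Theorem \ref{mixed}}

Let $\gamma$ be the law of $g$, let $\Aa=\{F_\beta\le Nx\}$, and let $n_q=\binom Nq$.

\smallskip\noindent
$\bullet$ \textbf{Lower bound.}
Let $0<t'<t$. Let $\rho$ be the law obtained by multiplying $g_A$ by $\eps$ when $|A|<p$, and by $t'$ when $|A|=p$. For small $\eps>0$, Lemma \ref{trunc} and Gaussian concentration give $\rho(\Aa)\to1$. Moreover $\Ent(\rho\mid\gamma)=n_p\psi(t')+O(N^{p-1})$. Using \eqref{ent} and letting $t'\to t$, we get
\begin{equation}\label{low}
-\log\gamma(\Aa)\le n_p(\psi(t)+o(1)).
\end{equation}

\smallskip\noindent
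$\bullet$ \textbf{Upper bound.}
Let $T=(T_A)$ be the map of Fact \ref{ot} for $\Aa$. Sign symmetry gives $\EE T_A=0$, so $\EE T_A^2\le1$ by the Poincar\'e inequality. By uniqueness, $T$ commutes with permutations of the sites. Hence the number
\[
t_q=\EE[g_AT_A]=\EE\,\partial_AT_A\in(0,1]
\]
depends only on $q=|A|$ and on $N$. Hadamard's inequality $\det\nabla T\le\prod_A\partial_AT_A$ and Jensen's inequality give
\begin{equation}\label{had}
-\log\gamma(\Aa)=\Ea(T)\ge\sum_qn_q\psi(t_q)+\frac12\sum_A\EE(T_A-t_{|A|}g_A)^2 .
\end{equation}
By \eqref{low}, the left side is $O(N^p)$. So $t_q\to1$ for $q>p$.

Put $G_A=t_{|A|}g_A$ if $|A|\ge p$ and $G_A=0$ otherwise, and let $U=T-G$. Then $\EE[g_AU_A]=0$ for $|A|\ge p$. From $\EE U_A^2\le1$ and \eqref{had}, we also get
\[
\sum_{|A|=q}\EE U_A^2\le CN^{\min(p,q)} .
\]

Suppose first that $\beta<\infty$, and fix $s>0$. We have $e^{s\mathcal L}T=e^{-s}G+e^{s\mathcal L}U$. By the convexity of $F_\beta'$, used twice, and the symmetry of the semigroup,
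\begin{align*}
Nx&\ge\EE F'_\beta(T)\ge\EE F_\beta'(e^{s\mathcal L}T)\\
&\ge\EE F'_\beta(e^{-s}G)+\sum_qa_qN^{-(q-1)/2}\sum_{|A|=q}\EE\big[U_A\,e^{s\mathcal L}m_A\big].
\end{align*}
Here $m_A$ is the Gibbs average of $\sigma_A$ on $\Sigma_N'$ for the disorder $e^{-s}G$. Lemma \ref{hermite} applies to it, with the coefficients $e^{-s}t_qa_q\mathbf 1_{q\ge p}$. Since $\EE[U_Ac_Ag_A]=0$ for every $A$, the Cauchy--Schwarz inequality bounds the term of index $q$ by $N^{\theta+o(1)}$, where
\[
\theta=-\frac{q-1}2+\frac{\min(p,q)}2+\frac q4+1-\frac p2\le\frac32-\frac p4\le\frac34 .
\]
So $\EE F'_\beta(e^{-s}G)\le Nx+o(N)$.

Let $t_*$ be a limit point of $t_p$ as $N\to\infty$. Using Lemma \ref{trunc} and then letting $s\to0$, we obtain
\[
\Phi_\beta(0,\dots,0,t_*a_p,a_{p+1},\dots,a_{\bar p})\le x .
\]
If $\beta=\infty$, the same argument applies to $F'_{\beta'}\le F_\infty$ for every finite $\beta'$, and we reach the same inequality by letting $\beta'\to\infty$. In both cases $t_*\le t$. As $\psi$ is decreasing on $(0,1]$, \eqref{had} gives $-\log\gamma(\Aa)\ge n_p(\psi(t)-o(1))$. \hfill$\Box$

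\section{Proof of Corollary \ref{cond}}\label{sec:cor}

In terms of the quantile function,
\[
I(\nu)=\frac14\int_0^1Q_\nu(u)^2\,du-\iint_{u<v}\log\big(Q_\nu(v)-Q_\nu(u)\big)\,du\,dv-\frac38,
\]
which is strictly convex in $Q_\nu$. Since $F_\beta$ is convex and $D_N(\nu)$ is linear in $Q_\nu$, the constraint $\Pa_\beta(\nu)\le x$ is also convex in $Q_\nu$. So there is at most one minimizer.

By Theorem \ref{intro}, $\kappa_N\to K_\beta(x)$. Any measure $\nu$ provided by Proposition \ref{upper} satisfies $\Pa_\beta(\nu)\le x$, hence $I(\nu)\ge K_\beta(x)$. The inequality in that proposition then forces $I(\nu)=K_\beta(x)$ and
\[
\frac1N\,\EE\big|T(W_N)-OD_N(\nu)O^T\big|^2\to0
\]
along the corresponding subsequence. Thus $\nu$ is the unique minimizer $\nu_x$, and the convergence holds along the whole sequence. It remains to take $\widehat W_N=T(W_N)$. \hfill$\Box$

\end{document}
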